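\documentclass{amsart}
\usepackage{amscd}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\de}{\partial}
\newcommand{\x}{\times}
\newcommand{\Emb}{\mathit{Emb}}
\newcommand{\Imm}{\mathit{Imm}}
\newcommand{\Inj}{\mathit{Inj}}
\newcommand{\Map}{\mathit{Map}}
\newcommand{\Diff}{\mathit{Diff}}
\newcommand{\Top}{\mathit{Top}}
\newcommand{\con}{\mathit{con}}

\newtheorem{thm}{Theorem}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{Knots, operads and smooth structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the weak homotopy type of the space of smooth knots in a smooth manifold depends only on the underlying topological manifold, in every dimension other than four and for all orientable or open four-manifolds. This settles the orientable case of a question by Viro. The same holds for links and for unparametrized knots, but not for framed knots. The smooth structure enters only through a section of a fibration whose fiber is a double delooping of the space of long knots. We construct this section from a topological hyperplane. In dimension four we remove the contribution of the Rokhlin invariant by an Alexander trick in Freedman's contractible manifold.
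\end{abstract}

\maketitle

\section{Introduction}

Let $\Emb(L,M)$ be the space of smooth embeddings of a closed 1-manifold $L$ into a smooth $n$-manifold $M$, with the $C^\infty$ topology. For $L=S^1$ this is the space of knots in $M$. If $n>3$ its components are just homotopy classes of maps, but its higher homotopy is very rich. Viro \cite{Viro} asked whether the algebraic topology of the space of knots in a 4-manifold is sensitive to the smooth structure. The question makes sense in any dimension.

Arone and Szymik \cite{AS} proved that the quadratic Goodwillie-Weiss approximation to $\Emb(S^1,M)$ is independent of the smooth structure. This approximation controls the homotopy groups in degrees below $2n-6$. Knudsen and Kupers \cite{KnK} proved that homeomorphic simply connected compact 4-manifolds have equivalent spaces of knots. Their argument needs a homeomorphism whose topological derivative is homotopic to an isomorphism of tangent vector bundles. A general homeomorphism does not have this property, and in high dimension the tangent bundles need not even be isomorphic \cite{Milnor}. We show that the conclusion holds nevertheless.

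\begin{thm} \label{high}
Let $M$ and $M'$ be homeomorphic smooth manifolds of dimension $n\neq 4$. Then $\Emb(L,M)$ and $\Emb(L,M')$ are weakly equivalent for every closed 1-manifold $L$.
\end{thm}

For example, the space of knots does not distinguish exotic spheres or exotic tori from the standard ones.

A homeomorphism $f:M\to M'$ of smooth 4-manifolds has a Casson-Sullivan invariant $cs(f)\in H^3(M;\Z/2)$. This is the obstruction to making its derivative linear.

\begin{thm} \label{four}
Let $f:M\to M'$ be a homeomorphism of connected smooth 4-manifolds. Suppose that $M$ is orientable, or that $M$ is not compact, or that $w_1(M)\cup cs(f)=0$. Then $\Emb(L,M)$ and $\Emb(L,M')$ are weakly equivalent for every closed 1-manifold $L$.
\end{thm}

There is no hypothesis on the fundamental group. Manifolds have no boundary here; a manifold with boundary can be replaced by its interior. In both theorems the equivalence is a chain of $\Diff(L)$-equivariant maps, compatible with the maps to the spaces of all continuous maps. Hence the spaces of unparametrized knots and links, oriented or not, are equivalent too. One case of Viro's question is left open: that of closed non-orientable 4-manifolds with $w_1\cup cs(f)\neq0$.

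The theorems are statements about a double delooping of the space $\Emb_n$ of long knots in $\R^n$. Salvatore \cite{Sa} proved that $\Emb_n$ is a double loop space for $n>3$, and that there is a fiber sequence of double loop spaces with a section
$$\Emb_n \to \Emb'_n \rightleftarrows \Omega^2S^{n-1},$$
where $\Emb'_n$ is the space of long knots modulo immersions. Dwyer-Hess \cite{DH} and Turchin \cite{Tu} identified $\Emb'_n$ with $\Omega^2V_n$, where $V_n$ is the derived space of maps from the little 1-discs operad to the little $n$-discs operad. The delooped counterpart of Salvatore's sequence is a fibration $V_n\to S^{n-1}$, with a section given by straight lines. The fibration is natural for homeomorphisms of $\R^n$, but the section uses the linear structure.

It follows from work by Boavida de Brito and Weiss \cite{BW} that $\Emb(L,M)$ sees the smooth structure only through this section, taken over the unit tangent bundle of $M$. That bundle has dimension $2n-1$, and the fiber of $V_n\to S^{n-1}$ has nontrivial homotopy from degree $2n-4$ on. So two smooth structures cannot be compared by a connectivity argument.

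We prove that the section can be defined using only a splitting $\R^n=\R^{n-1}\x\R$, in a way that is natural for all homeomorphisms of $\R^{n-1}$. For $n\geq5$ this suffices, by the stability theorem for $\Top(n)/O(n)$. In dimension four stability fails because of the Rokhlin invariant. We show by a separate global argument that the corresponding class does not move the section.

Framed knots behave differently. The following is an easy consequence of an example by Milnor.

\begin{prop} \label{framed}
There are homeomorphic smooth manifolds whose spaces of framed knots are not weakly equivalent.
\end{prop}

The paper is arranged as follows. In section \ref{s2} we recall configuration categories and reduce the theorems to a comparison of sections. In section \ref{s3} we construct the topological section and prove theorem \ref{high}. Section \ref{s4} treats dimension four and proves theorem \ref{four}. Section \ref{s5} contains the proof of proposition \ref{framed}.

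\section{Configuration categories and knots} \label{s2}

We work with spaces up to weak equivalence, and pass to singular complexes or functorial replacements without comment. An equivalence of spaces with a group action is a chain of equivariant maps that are weak equivalences of the underlying spaces. We write $J=(-1,1)$ and $I=[-4,4]$. We denote by $C(M)$ the space of ordered pairs of distinct points of $M$, and by $\Inj(U,M)$ the space of injective continuous maps $U\to M$.

The configuration category $\con(M)$ of a {\em topological} manifold $M$ is a topological category over the category of finite sets \cite[section 3]{BW}. Its objects are the ordered configurations in $M$. Its morphisms are given by paths of configurations along which points may collide, and then stay together. There is also a local version $\con^{loc}(M)$. For a 1-manifold $U$ let
$$F(U,M)=\R\Map(\con(U),\con(M)),\qquad F^{loc}(U,M)=\R\Map(\con^{loc}(U),\con^{loc}(M))$$
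be the derived mapping spaces over finite sets. We think of their points as formal embeddings and formal immersions. An injective continuous map induces a functor of configuration categories. Thus $F$ and $F^{loc}$ are continuous functors of both variables for such maps, and there are natural maps
$$\Inj(U,M)\to F(U,M)\to F^{loc}(U,M),\qquad F(U,M)\to\Map(U,M).$$
Evaluation at the configuration $(-\frac12,\frac12)$ gives a natural map $\pi:F(J,M)\to C(M)$.

There is a version for manifolds with boundary, in which points may exit to the boundary \cite[section 6]{BW}. Let $N$ be a manifold with boundary, with interior $N^\circ$. A {\em boundary condition} is an injective map from the collar $I_0=[-4,-2)\cup(2,4]$ to $N$, sending exactly the two end points to $\de N$. The space $F_\de(I,N)$ is the homotopy fiber, over the boundary condition, of the restriction
$$\R\Map(\con(I),\con(N))\to\R\Map(\con(I_0),\con(N)),$$
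where the mapping spaces are taken over based finite sets. An injective map $I\to N$ that extends the boundary condition and sends the interior to $N^\circ$ defines a point of $F_\de(I,N)$. An embedding of $J$ into the interior of $I$ induces a restriction $F_\de(I,N)\to F(J,N^\circ)$, which depends continuously on the embedding.

We need the following results. Parts (b) and (c) include the convergence theorem of Goodwillie, Klein and Weiss \cite{GW,GK}.

\begin{thm} {\rm (Boavida de Brito-Weiss \cite[sections 4--8]{BW})} \label{bw}
Let $M$ be a smooth manifold of dimension $n\geq4$.
\begin{enumerate}
\item[(a)] The functor $F^{loc}(-,M)$ is a homotopy sheaf for open covers. The space $F^{loc}(J,M)$ is equivalent, naturally for open embeddings, to the total space of a bundle over $M$ with fiber $F(J,\R^n)$. This fiber is equivalent to the derived space of operad maps from the little 1-discs to the little $n$-discs.
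\item[(b)] For a closed 1-manifold $L$ the following square is homotopy cartesian:
$$\begin{CD}
\Emb(L,M) @>>> F(L,M)\\
@VVV @VVV\\
\Imm(L,M) @>>> F^{loc}(L,M).
\end{CD}$$
\item[(c)] Let $N$ be a smooth $n$-manifold with boundary, with a smooth boundary condition transverse to $\de N$. Then the analogous square with upper row $\Emb_\de(I,N)\to F_\de(I,N)$ is homotopy cartesian. Its lower row is obtained from $\Imm(J,N^\circ)\to F^{loc}(J,N^\circ)$ by taking spaces of paths with fixed end points.
\item[(d)] {\rm (Alexander trick)} For the boundary condition given by a diameter, $F_\de(I,D^n)$ is weakly contractible.
\end{enumerate}
\end{thm}

From now on $V_n=F(J,\R^n)$ and $C_n=C(\R^n)\simeq S^{n-1}$. The space $V_n$ is $(n-2)$-connected for $n\geq4$ \cite{GoW}; we only use that it is simply connected.

The map $\pi:V_n\to C_n$ is equivariant for the group $\Top(n)$ of homeomorphisms of $\R^n$. It is also equivariant for the commuting action of $\Z/2$ that reverses $J$ and exchanges the two points. So a topological $\R^n$-bundle $\xi$ has associated bundles $V(\xi)$ and $C(\xi)$, and a $\Z/2$-map $\pi:V(\xi)\to C(\xi)$.

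\begin{defi}
A ruling of $\xi$ is a $\Z/2$-space $Y$ with an equivariant map $Y\to V(\xi)$ whose composite with $\pi$ is a weak equivalence $Y\to C(\xi)$. Two rulings are equivalent if they are connected by a chain of rulings and equivariant maps over $V(\xi)$.
\end{defi}

In other words, a ruling is an equivariant homotopy section of $\pi$. Equivariantly homotopic maps give equivalent rulings, by means of a cylinder. Let $\cS_n$ be the $\Top(n)$-space of $\Z/2$-equivariant homotopy sections of $\pi:V_n\to C_n$. Equivalence classes of rulings of $\xi$ correspond to vertical homotopy classes of sections of the associated bundle with fiber $\cS_n$. A ruling of the single space $\R^n$ that is equivariant for a subgroup $G\subset \Top(n)$ gives a ruling of every bundle with structure group $G$.

The {\em linear ruling} $\lambda:C_n\to\Inj(J,\R^n)\to V_n$ sends $(a,b)$ to the affine map with values $a$ and $b$ at $-\frac12$ and $\frac12$. It is $O(n)$-equivariant, and hence defines a map
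$$\delta:\Top(n)/O(n)\to\cS_n,\qquad g\mapsto g\lambda .$$

By Kister's theorem \cite{Ki}, a topological $n$-manifold $M$ has a tangent $\R^n$-bundle $\tau$, with a map $\exp:\tau\to M$ that is the identity on the zero section and an open embedding on each fiber. The pair $(\tau,\exp)$ is unique up to isomorphism and isotopy. A smooth structure on $M$ determines a lift $t:M\to BO(n)$ of the classifying map $M\to B\Top(n)$ of $\tau$, and so a linear ruling of $\tau$.

The next lemma is modelled on the argument in \cite{KnK}, where the lifts themselves are homotopic.

\begin{lem} \label{red}
Let $M_0$ and $M_1$ be smooth structures on a topological manifold $M$ of dimension $n\geq4$. If their linear rulings are equivalent, then $\Emb(L,M_0)$ and $\Emb(L,M_1)$ are equivalent as $\Diff(L)$-spaces over $\Map(L,M)$.
\end{lem}

\begin{proof}
The exponential induces a $\Z/2$-map $V(\tau)\to F(J,M)$. Using the smooth exponential of $M_i$, we see that its composite with the $i$-th linear ruling factors as
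$$C(TM_i)\to\Emb(J,M_i)\to F(J,M).$$
The first map is a weak equivalence, since both spaces are equivalent to the unit tangent bundle. So is the inclusion $\Emb(J,M_i)\to\Imm(J,M_i)$. The hypothesis therefore implies that $\Imm(J,M_0)$ and $\Imm(J,M_1)$ are equivalent as $\Z/2$-spaces over $F^{loc}(J,M)$.

A continuous homotopy sheaf on the category of smooth 1-manifolds and embeddings is determined by its value $X$ on $J$, together with the action of $\Emb(J,J)\simeq\Z/2$. Namely, its value on $L$ is naturally the derived space of equivariant maps from the orientation cover of $L$ to $X$. This description is natural for maps of sheaves. Hence $\Imm(L,M_0)$ and $\Imm(L,M_1)$ are equivalent as $\Diff(L)$-spaces over $F^{loc}(L,M)$. The right column of the square in theorem \ref{bw}(b) does not involve the smooth structure, so we conclude by taking homotopy pullbacks.
\end{proof}

We shall also use the following facts from smoothing theory, due to Kirby-Siebenmann \cite[Essay V, section 5]{KS} for $m\geq5$ and to Quinn \cite[8.7A]{FQ} for $m=4$.

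\begin{thm} \label{stab}
For $m\geq4$ the map $\Top(m)/O(m)\to\Top/O$ is $(m+1)$-connected. The space $\Top/O$ is 2-connected, with $\pi_3=\Z/2$ and $\pi_4=0$.
\end{thm}

\section{Hairpins and topological invariance} \label{s3}

The graph of any path is injective. Budney \cite{Bu} used this to show that long knots can be untied in one more dimension. We use curves whose height rises and then falls. Injectivity of such a curve is a condition on pairs of points only, and the resulting space of curves is the path space by which Nash \cite{Na} recovered the tangent sphere bundle from the topology.

Let $N$ be a topological manifold of dimension $n-1$.

\begin{defi}
A hairpin in $N$ is a continuous map $\phi:I\to N$ that is constant on $[-4,-2]$ and on $[2,4]$, and satisfies $\phi(-t)\neq\phi(t)$ for all $t\neq0$. We write $H(N)$ for the space of hairpins.
\end{defi}

For a hairpin $\phi$ the curve
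$$\hat\phi:I\to N\x\R,\qquad \hat\phi(t)=(\phi(t),\,4-|t|)$$
is injective, because only $t$ and $-t$ have the same height. We slide a window along it: for $u\in[-3,3]$ define $\hat\phi_u\in\Inj(J,N\x\R)$ by $\hat\phi_u(t)=\hat\phi(u+t)$. The extreme windows are vertical segments,
$$\hat\phi_{-3}(t)=(\phi(-4),1+t),\qquad \hat\phi_{3}(t)=(\phi(4),1-t).$$
Let
$$K(N)=N\;\cup\; H(N)\x[-3,3]\;\cup\; N$$
be the double mapping cylinder of the evaluations at $-4$ and $4$. The windows define a map
$$\eta_N:K(N)\to\Inj(J,N\x\R)\to F(J,N\x\R).$$
It is natural for open embeddings of $N$. It is $\Z/2$-equivariant, where the involution of $K(N)$ reverses $\phi$ and changes the sign of $u$. We write $\eta$ for $\eta_{\R^{n-1}}$.

\begin{prop} \label{hair}
The map $\eta:K(\R^{n-1})\to V_n$ is a $\Top(n-1)$-equivariant ruling of $\R^n$. As an $O(n-1)$-equivariant ruling it is equivalent to $\lambda$.
\end{prop}

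\begin{proof}
A hairpin in $\R^{n-1}$ is determined by the two paths $\frac12(\phi(t)+\phi(-t))$ and $d(t)=\frac12(\phi(t)-\phi(-t))$, for $t\in[0,2]$. The first path is arbitrary. The second is subject only to $d(0)=0$ and $d(t)\neq0$ for $t>0$. Contract the first path to zero. Then replace $d$ on $[0,s]$ by the linear path from $0$ to $d(s)$, letting $s$ grow from $0$ to $2$, and rescale. This deforms $H(\R^{n-1})$ onto the sphere of hairpins
$$\phi_v(t)=\max(-2,\min(t,2))\,v,\qquad v\in S^{n-2}.$$
Let $K_0\subset K(\R^{n-1})$ be the double mapping cylinder of this sphere, with the same two ends. It is invariant under $O(n-1)\x\Z/2$, and its inclusion is a weak equivalence.

The curve $\hat\phi_v$ is polygonal, with successive velocities
$$(0,1),\qquad (v,1),\qquad (v,-1),\qquad (0,-1).$$
Thus $\hat\phi_{v,u}(\frac12)-\hat\phi_{v,u}(-\frac12)=(a(u)v,b(u))$, where $(a,b)$ is a path from $(0,1)$ to $(0,-1)$ in the half plane $a\geq0$ with the origin removed. Such a path is unique up to homotopy. So $\pi\eta|_{K_0}$ is identified up to homotopy with the standard homeomorphism $\Sigma S^{n-2}\cong S^{n-1}$. Hence $\pi\eta$ is a weak equivalence, and the first statement follows by naturality.

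On $K_0$, deform each window linearly to the affine map with the same values at $\pm\frac12$. A window contains at most one corner, so its velocities are at most two consecutive vectors $p,q$ of the list above, and $p\cdot q\geq0$. The velocity of the affine map is a convex combination of $p$ and $q$. Throughout the deformation the inner product of the curve with $p+q$ is therefore strictly increasing, and the curve stays injective. The deformation is constant on the two ends of $K_0$, and it is $O(n-1)\x\Z/2$-equivariant. It is a homotopy from $\eta|_{K_0}$ to $\lambda\circ\pi\eta|_{K_0}$, which proves the second statement.
\end{proof}

{\em Proof of theorem \ref{high}}.
For $n\leq3$ homeomorphic smooth manifolds are diffeomorphic, by a diffeomorphism homotopic to the given homeomorphism. So let $n\geq5$, and regard $M$ and $M'$ as two smooth structures on one topological manifold. Let $Q$ be the homotopy pushout of
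$$BO(n)\leftarrow BO(n-1)\to B\Top(n-1).$$
It maps to $B\Top(n)$. By proposition \ref{hair} the linear ruling over $BO(n)$ and the hairpin ruling over $B\Top(n-1)$ are equivalent over $BO(n-1)$. They glue to a ruling of the $\R^n$-bundle over $Q$.

We claim that the homotopy fiber of $Q\to B\Top(n)$ is $n$-connected. This fiber is the homotopy pushout of $A\leftarrow X\to B$, where
$$A=\Top(n)/O(n),\qquad X=\Top(n)/O(n-1),\qquad B=\Top(n)/\Top(n-1).$$
On fibers over $B$, the map $X\to A\x B$ is the stabilization
$$\Top(n-1)/O(n-1)\to\Top(n)/O(n),$$
which is $n$-connected by theorem \ref{stab}. Hence $X\to A\x B$ is $n$-connected, and the map from the homotopy pushout to the join $A*B$ is $(n+1)$-connected. On fibers over $A$, the map $X\to A\x B$ is $S^{n-1}\to B$, so $B$ is $(n-2)$-connected. Since $A$ is 2-connected, $A*B$ is $(n+2)$-connected. The claim follows.

The two smooth structures give two lifts of $M\to B\Top(n)$ to $BO(n)$, and hence to $Q$. As $M$ has dimension $n$, the lifts to $Q$ are vertically homotopic by the claim. They pull back the ruling over $Q$ to the two linear rulings, which are therefore equivalent. Now apply lemma \ref{red}. $\Box$

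\medskip

The claim also shows that every topological manifold of dimension at least five has a lift to $Q$, unique up to vertical homotopy. The homotopy pullback of theorem \ref{bw}(b) then assigns to it a well defined homotopy type of ``smooth knots'', even if it has no smooth structure.

\section{Contractible manifolds and dimension four} \label{s4}

Let $A=\Top(4)/O(4)$. By theorem \ref{stab} this space is 2-connected, $\pi_3A=\Z/2$ and $\pi_4A=0$. Let $\rho$ be the generator of $\pi_3A$. Since $\Top(3)/O(3)$ is contractible, $\rho$ does not come from dimension three, and the previous proof breaks down. We prove instead the following.

\begin{prop} \label{rok}
The class $\delta_*\rho\in\pi_3(\cS_4)$ is zero.
\end{prop}

We first extend the Alexander trick. The idea that embedding calculus cannot tell a contractible manifold from a disc appears, for spaces of homeomorphisms, in work by Galatius and Randal-Williams \cite{GRW} and by Krannich and Kupers \cite{KrK}.

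\begin{lem} \label{alex}
Let $N$ be a smooth manifold with boundary, of dimension $n\geq4$, with contractible interior. For any boundary condition that extends to a smooth neat embedding of $I$, the space $F_\de(I,N)$ is weakly contractible.
\end{lem}

\begin{proof}
The embedded arc has an open tubular neighbourhood $N_0\cong I\x\R^{n-1}$, which is also a tubular neighbourhood of a diameter in $D^n$. By theorem \ref{bw}(d) it is enough to show that $F_\de(I,N_0)\to F_\de(I,N)$ is a weak equivalence, and to apply this also to $D^n$ in place of $N$.

The complement of $k$ points in $N^\circ$ is simply connected. Its reduced homology is freely generated by $k$ small spheres, and the same holds for $N_0^\circ$. By the Fadell-Neuwirth fibrations, $N_0^\circ\subset N^\circ$ induces weak equivalences on all ordered configuration spaces, and also on the spaces of configurations with a unit tangent vector at each point. Up to equivalence these are the spaces of embeddings of a collar of $\de I$ together with finitely many open intervals. The space $\Emb_\de(I,N)$ is their homotopy limit \cite{GW,GK}. So $\Emb_\de(I,N_0)\to\Emb_\de(I,N)$ is a weak equivalence.

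Now compare the squares of theorem \ref{bw}(c) for $N_0$ and $N$. The lower rows are both equivalent to $\Omega S^{n-1}\to\Omega V_n$, by part (a), and the map between them is an equivalence. Since the squares are cartesian, the right vertical maps have equivalent homotopy fibers over the image of a point of $\Omega S^{n-1}$. As $\Omega V_n$ is connected, the map on upper right corners is a weak equivalence.
\end{proof}

{\em Proof of proposition \ref{rok}}.
Let $P$ be the Poincar\'e homology sphere. By Freedman \cite{Fr} it bounds a compact contractible topological manifold $\Delta$, and the double of $\Delta$ is homeomorphic to $S^4$. We can thus assume that $\Delta\subset\R^4$, and that $P$ has a bicollar $P\x\R\subset\R^4$ meeting $\Delta$ in $P\x[0,\infty)$.

\medskip

{\em Step 1: a representative of $\rho$.}
Using a parallelization of $P$, choose a smooth family of open embeddings $e_x:\R^3\to P$ with $e_x(0)=x$, for $x\in P$. Put
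$$g_x=e_x\x id:\R^4\to P\x\R\subset\R^4.$$
By \cite{Ki} the space of topological self-embeddings of $\R^4$ is weakly equivalent to $\Top(4)$, so we obtain a map $g:P\to A$.

The inclusion in $\R^4$ trivializes the topological tangent bundle of $\Delta$. In this trivialization, $g$ is the linear structure coming from the smooth collar $P\x\R$. The obstruction to extending $g$ over $\Delta$ is the Kirby-Siebenmann invariant of $\Delta$. It equals the Rokhlin invariant of $P$, which is $1$ \cite[10.2B]{FQ}. Since $[P,A]=H^3(P;\Z/2)$, we have $g\simeq\rho\circ c$, where $c:P\to S^3$ has degree one.

The mapping cone of $c$ is simply connected and acyclic, hence contractible. If $\delta\rho c$ is nullhomotopic, then $\delta\rho$ extends over this cone and is nullhomotopic too. So it suffices to show that $\delta g:P\to\cS_4$ is nullhomotopic.

The map $\delta g$ is a ruling of the trivial bundle $P\x\R^4$. By proposition \ref{hair} we may represent it by the family $g_x\circ\eta$ in place of $g_x\circ\lambda$. All windows have positive height, so $\eta_P$ takes values in $F(J,\Delta^\circ)$. By naturality of the hairpin construction, the family $g_x\circ\eta$ is the composite
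\begin{equation} \label{fam}
P\x K(\R^3)\longrightarrow K(P)\stackrel{\eta_P}{\longrightarrow}F(J,\Delta^\circ)\longrightarrow V_4,
\end{equation}
where the first map is induced by the embeddings $e_x$.

\medskip

{\em Step 2: formal arcs in $\Delta$.}
Fix a Riemannian metric on $P$. For $(x,y)\in C(P)$ let $B_x$ and $B_y$ be small open balls around $x$ and $y$ with disjoint closures, whose common radius is a smooth symmetric function of $(x,y)$. Set
$$N_{x,y}=\Delta^\circ\cup B_x\cup B_y\subset\Delta .$$
This is a topological manifold with boundary. We give it the boundary condition
$$t\mapsto(x,4+t)\ \text{ on }[-4,-2),\qquad t\mapsto(y,4-t)\ \text{ on }(2,4].$$
Isotopies of $P$, tapered off along $P\x[3,4]$, show that the $N_{x,y}$ form a fiber bundle over $C(P)$ of manifolds with boundary condition. Let $\cN\to C(P)$ be the associated bundle with fibers $F_\de(I,N_{x,y})$. Reversal of $I$ gives an involution of $\cN$ covering the exchange of $x$ and $y$.

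Each $N_{x,y}$ is a connected non-compact 4-manifold, so it has a smooth structure \cite[8.2]{FQ}. By uniqueness of collars we can choose this structure so that the boundary condition extends to a smooth neat arc. The interior $\Delta^\circ$ is contractible, and so $F_\de(I,N_{x,y})$ is weakly contractible by lemma \ref{alex}. The smooth structure is used only for this statement about a single fiber. We conclude that $\cN\to C(P)$ is a weak equivalence.

Let $D$ be the double mapping cylinder of the two projections $P\leftarrow\cN\to P$. Restriction to the windows $(u-1,u+1)\subset I$ gives a map
$$\cN\x[-3,3]\to F(J,\Delta^\circ).$$
For $u=\pm3$ the window lies in the collar $I_0$. A point of the homotopy fiber $F_\de(I,N_{x,y})$ includes a path from its restriction to $I_0$ to the boundary condition, and this joins the extreme windows to the vertical segments over $x$ and $y$. We get a $\Z/2$-map
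$$\sigma:D\to F(J,\Delta^\circ)\to V_4 .$$

For a hairpin $\phi$ in $P$, with $x=\phi(-4)$ and $y=\phi(4)$, the curve $\hat\phi$ is an injective map $I\to N_{x,y}$ that satisfies the boundary condition. This defines a map $H(P)\to\cN$ compatible with the two projections, and hence a $\Z/2$-map $K(P)\to D$. By construction, its composite with $\sigma$ is equivariantly homotopic to the map $K(P)\to V_4$ in (\ref{fam}).

\medskip

{\em Step 3: $\sigma$ is a ruling.}
We must show that $\pi\sigma:D\to C_4\simeq S^3$ is a weak equivalence. The space $D$ is equivalent to the double mapping cylinder of $P\leftarrow C(P)\to P$. We have $\pi_1C(P)=\pi_1P\x\pi_1P$, so $D$ is simply connected by van Kampen's theorem. Both projections $C(P)\to P$ are bundles with acyclic fiber $P\setminus\{*\}$, and so they are homology equivalences. Therefore the inclusion $P\to D$ of the first end is a homology equivalence.

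On this end, $\pi\sigma$ sends $x$ to the pair $((x,\frac12),(x,\frac32))$. The second point lies in the contractible manifold $\Delta'=\Delta\setminus(P\x[0,1))$, and the first lies outside it. So we can deform the second point to a fixed point $p\in\Delta'$. The degree of the resulting map $P\to S^3$ is the winding number of $P\x\{\frac12\}$ around $p$, which is $\pm1$. Thus $\pi\sigma$ is a homology equivalence of simply connected spaces, as required.

\medskip

By step 2 the family (\ref{fam}) factors, up to equivariant homotopy over $P$, as
$$P\x K(\R^3)\longrightarrow P\x D\stackrel{id\x\sigma}{\longrightarrow}P\x V_4 .$$
By step 3 the second map is a ruling of $P\x\R^4$. Hence $\delta g$ is equivalent to this constant ruling, that is, $\delta g$ is nullhomotopic. $\Box$

\medskip

{\em Proof of theorem \ref{four}}.
By means of $f$ we have two smooth structures on $M$, and two lifts $t_0,t_1:M\to BO(4)$ of the same map to $B\Top(4)$. They are sections of a bundle with fiber $A$, and $\delta$ maps this bundle to the bundle with fiber $\cS_4$. Their primary difference class in $H^3(M;\pi_3A)$ is $cs(f)$. By lemma \ref{red} it is enough to show that $\delta t_0$ and $\delta t_1$ are vertically homotopic.

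If $M$ is not compact, it is homotopy equivalent to a 3-dimensional complex. We can assume that $t_0$ and $t_1$ agree on the 2-skeleton. On each 3-cell they differ by an element of $\pi_3A$, and $\delta$ kills this element by proposition \ref{rok}. So $\delta t_0\simeq\delta t_1$.

If $M$ is compact, then $w_1(M)\cup cs(f)=0$ under either of the other two hypotheses. Choose an embedded circle $\gamma$ that is Poincar\'e dual to $cs(f)$. Then $w_1$ vanishes on $\gamma$. So $\gamma$ has a tubular neighbourhood $S^1\x D^3$, over which the vector bundle $t_0$ is trivial. Define a lift $t'$ that agrees with $t_0$ outside this neighbourhood, and is given inside it by
$$S^1\x D^3\longrightarrow D^3/\de D^3\stackrel{\rho}{\longrightarrow}A.$$
The difference class of $t_0$ and $t'$ is dual to $\gamma$, so the difference class of $t'$ and $t_1$ is zero. Since $\pi_4A=0$, we have $t'\simeq t_1$. By proposition \ref{rok} the map $\delta\rho$ is nullhomotopic relative to $\de D^3$. Hence $\delta t_0\simeq\delta t'\simeq\delta t_1$. $\Box$

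\medskip

If $w_1\cup cs(f)\neq0$, the circle $\gamma$ reverses orientation. We would then need a nullhomotopy of $\delta\rho$ that is compatible with a reflection. The proof for non-compact manifolds shows that the two rulings are equivalent over the complement of a point. What remains is one obstruction class in $H^4(M;\pi_4\cS_4)$, with twisted coefficients. We do not know whether it vanishes, for instance for the fake projective spaces of Cappell and Shaneson \cite{CS}.

\section{Framed knots} \label{s5}

Let $M$ be an oriented Riemannian $n$-manifold, and let $Fr(M)$ be its bundle of oriented orthonormal frames. As in \cite{Sa}, a framed knot is a knot together with a lift to $Fr(M)$ whose first vector is the unit tangent vector. We write $f\Emb(S^1,M)$ for the space of framed knots.

\medskip

{\em Proof of proposition \ref{framed}}.
Let $X=S^7\cup_7e^8$. Milnor \cite[section 9]{Milnor} constructs homeomorphic open manifolds $M_0$ and $M_1$, homotopy equivalent to $X$, such that the tangent bundle of $M_0$ is trivial and that of $M_1$ is stably nontrivial. After multiplying by a euclidean space we can assume that their dimension $n$ is at least $12$. By general position and the Smale-Hirsch theorem, the map $f\Emb(S^1,M_i)\to\Map(S^1,Fr(M_i))$ is bijective on components and an isomorphism on $\pi_6$. In the component of the constant loops this group is
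$$\pi_6Fr(M_i)\oplus\pi_7Fr(M_i)=\pi_7Fr(M_i),$$
since $\pi_6X=\pi_6SO(n)=0$. As $\pi_8X=0$, there is an exact sequence
$$0\to\pi_7SO(n)=\Z\to\pi_7Fr(M_i)\to\pi_7X=\Z/7\to0.$$
For $M_0$ we have $Fr(M_0)\simeq X\x SO(n)$, and every component of the space of framed knots has $\pi_6=\Z\oplus\Z/7$.

Suppose that the sequence split for $M_1$. Then the bottom cell of $X$ would lift to an element of order $7$. This element would extend to a map $X\to Fr(M_1)$ whose projection to $X$ is a homotopy equivalence, and the tangent bundle of $M_1$ would be trivial. So the sequence does not split, and $f\Emb(S^1,M_1)$ has a component with $\pi_6=\Z$. $\Box$

\end{document}
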